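\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{\partial\overline{\partial}}
\newcommand{\str}{\mathrm{str}}
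\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\Bl}{Bl}
\renewcommand{\setminus}{\smallsetminus}

\title[The $\partial\overline{\partial}$-lemma and $K$-equivalence]{The $\partial\overline{\partial}$-lemma and $K$-equivalence of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $K$-equivalent compact complex manifolds, K\"ahler or not, have $E_1$-isomorphic double complexes of differential forms. As a consequence, bimeromorphic Calabi--Yau manifolds have the same Hodge, Bott--Chern, and Aeppli numbers, and the $\partial\overline{\partial}$-lemma holds for one if and only if it holds for the other. The same is true for all smooth minimal models. For these manifolds, this answers in every dimension the question of whether the $\partial\overline{\partial}$-lemma is a bimeromorphic invariant. We also show that a hypothesis on the canonical bundles is necessary: in each dimension at least four, a single blow-up can destroy the $\partial\overline{\partial}$-lemma.
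\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If $X$ and $X'$ are birational smooth projective Calabi--Yau varieties, then
\[
	h^{p,q}(X) = h^{p,q}(X')
\]
for all $p,q$. This is a theorem of Kontsevich \cite{Kontsevich}, who refined Batyrev's result on Betti numbers \cite{Batyrev99}. Natural operations on Calabi--Yau manifolds, such as conifold transitions, lead out of the K\"ahler category, and there the Hodge numbers are only one invariant among many. The Fr\"olicher spectral sequence need not degenerate, and Bott--Chern and Aeppli cohomology need not agree with Dolbeault cohomology. The condition that restores the Hodge decomposition is the \emph{$\ddb$-lemma} of Deligne--Griffiths--Morgan--Sullivan \cite{DGMS}, which asks that every $d$-exact form of pure type be $\ddb$-exact. A compact complex manifold satisfying it is called a \emph{$\ddb$-manifold}. See \cite{Friedman, Popovici} for the role of this condition in non-K\"ahler Calabi--Yau geometry.

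It was shown in \cite[Theorem 5.22]{DGMS} that the $\ddb$-lemma descends along bimeromorphic holomorphic maps of compact complex manifolds. This raises the question of whether it is a bimeromorphic invariant, which has been asked by Alessandrini \cite{Alessandrini} and studied by many authors. Rao--Yang--Yang \cite{RYY}, Yang--Yang \cite{YY}, Angella--Suwa--Tardini--Tomassini \cite{ASTT}, and Stelzig \cite{StelzigBlowup} proved blow-up formulas for the relevant cohomology theories. These show that the blow-up of a $\ddb$-manifold along a submanifold of codimension at least two is a $\ddb$-manifold exactly when the center is one. Since points and curves are K\"ahler, weak factorization then gives a positive answer in dimension at most three. In higher dimension, this argument needs the $\ddb$-lemma to pass to submanifolds (see also \cite{Meng}), and we will see that it does not.

In this paper we give a positive answer for Calabi--Yau manifolds of every dimension, and more generally for smooth minimal models. We deduce it from an extension of Kontsevich's theorem to arbitrary compact complex manifolds, in which the Hodge numbers are replaced by the entire double complex of forms. The closest earlier result in the analytic setting that we know is due to Totaro \cite[Theorem 3.2]{Totaro}, who used the weight filtration to treat the Betti numbers of crepant resolutions of compact complex spaces. Betti numbers, however, do not detect the $\ddb$-lemma.

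Our approach makes no attempt to keep the $\ddb$-lemma along the way from $X$ to $X'$. Indeed, it can fail on every common resolution (Proposition~\ref{propNoCommonResolution}). We instead count the indecomposable summands of the double complex that are responsible for its failure, and we weight the contribution of each exceptional divisor as in Batyrev's stringy $E$-function \cite{Batyrev98}. The weighted count does not change under blow-ups.

\subsection{Main results}

Throughout, manifolds are connected unless they arise as intersections of submanifolds. A \emph{modification} is a bimeromorphic holomorphic map $p\colon W \to X$ of compact complex manifolds, and $K_{W/X}$ denotes the effective divisor cut out by its Jacobian determinant.

\begin{definition}
Compact complex manifolds $X$ and $X'$ are \emph{$K$-equivalent} if there are modifications $p\colon W \to X$ and $q\colon W \to X'$ such that $K_{W/X} = K_{W/X'}$.
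\end{definition}

\begin{remark}
By Proposition~\ref{propNefImpliesKEquivalent} below, it is equivalent to ask that $p^*K_X \cong q^*K_{X'}$, or merely that these line bundles have the same degree on every compact curve in $W$. In particular, any two crepant resolutions of a compact normal $\Q$-Gorenstein complex space are $K$-equivalent.
\end{remark}

We write $\cA_X = (\cA_X^{\bullet,\bullet}, \partial, \db)$ for the double complex of smooth complex-valued forms on $X$. A morphism of double complexes is an \emph{$E_1$-isomorphism} if it induces isomorphisms on both $\partial$-cohomology and $\db$-cohomology. Our first result is the following.

\begin{maintheorem}\label{mainKEquivalence}
Let $X$ and $X'$ be $K$-equivalent compact complex manifolds. Then there is an $E_1$-isomorphism $\cA_X \to \cA_{X'}$. In particular,
\begin{enumerate}[(a)]
\item $X$ and $X'$ have the same Hodge, Bott--Chern, and Aeppli numbers,
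\item their Fr\"olicher spectral sequences are isomorphic from the first page on, and
\item $X$ is a $\ddb$-manifold if and only if $X'$ is.
\end{enumerate}
\end{maintheorem}

We call a compact complex manifold $X$ \emph{minimal} if $K_X$ has nonnegative degree on every irreducible compact curve in $X$. This holds whenever $c_1(X) = 0$ in $H^2(X,\R)$, and so it covers all of the usual notions of non-K\"ahler Calabi--Yau manifold. Bimeromorphic minimal manifolds are $K$-equivalent, so we obtain the promised bimeromorphic invariance.

\begin{maincorollary}\label{mainMinimal}
The conclusions of Theorem~\ref{mainKEquivalence} hold for any two bimeromorphic minimal compact complex manifolds. In particular, the $\ddb$-lemma is a bimeromorphic invariant of compact complex manifolds with vanishing real first Chern class.
\end{maincorollary}

\begin{remark}
The $E_1$-isomorphism in Theorem~\ref{mainKEquivalence} is obtained by comparing multiplicities. We do not claim that it is canonical or that it respects wedge products.
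\end{remark}

\begin{remark}
The structure theory of double complexes and the blow-up formula that we use are due to Khovanov--Qi and Stelzig \cite{KhovanovQi, StelzigStructure, StelzigBlowup}. Using weak factorization in place of arc spaces to establish the invariance of Batyrev's formula is a known technique; see \cite{Wang, Aluffi}, and \cite{FuZhang} for K\"ahler manifolds. For projective varieties, Satriano--Sundbo \cite{SatrianoSundbo} and Annala--Satriano--Sundbo \cite{ASS} have studied the behavior under $K$-equivalence of other invariants that are additive on direct sums but not on exact sequences, namely integral cohomology and cohomology at the characteristic.
\end{remark}

Our last result shows that Corollary~\ref{mainMinimal} fails if only one of the two manifolds is assumed to be minimal.

\begin{maintheorem}\label{mainSharp}
\leavevmode
\begin{enumerate}[(a)]
\item For every $n \geq 4$, there is an $n$-dimensional $\ddb$-manifold $X$ with $K_X^{\otimes 2} \cong \cO_X$ and a smooth compact surface $S \subset X$ such that $\Bl_S X$ is not a $\ddb$-manifold.
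\item For every $n \geq 5$, there is an $n$-dimensional $\ddb$-manifold $X$ with $K_X^{\otimes 2} \cong \cO_X$ and a smooth compact threefold $N \subset X$ such that the Fr\"olicher spectral sequence of $\Bl_N X$ does not degenerate at $E_1$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Both bounds on $n$ are optimal: the $\ddb$-lemma is a bimeromorphic invariant in dimension at most three, and degeneration at $E_1$ is one in dimension at most four \cite{RYY, YY, StelzigBlowup}. The construction is elementary. It starts from the observation, used in \cite{ASTT, SferruzzaTomassini}, that a finite quotient of the Iwasawa manifold can satisfy the $\ddb$-lemma as an orbifold. We do not know an earlier reference for Theorem~\ref{mainSharp}, and we include it to show the need for the hypothesis of Theorem~\ref{mainKEquivalence}.
\end{remark}

\section{Preliminaries}

This section collects the known results on which our proofs depend.

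\subsection{Double complexes}

A \emph{double complex} will mean a $\Z^2$-graded complex vector space, nonzero in only finitely many bidegrees, with anticommuting differentials $\partial$ and $\db$ of bidegrees $(1,0)$ and $(0,1)$. A \emph{square} is a four-dimensional double complex with a basis $x, \partial x, \db x, \ddb x$, where $x$ is homogeneous. A \emph{zigzag} is an indecomposable double complex that is not a square, and a \emph{dot} is a one-dimensional zigzag.

\begin{theorem}[{\cite{KhovanovQi}, \cite[Section 1]{StelzigStructure}}]\label{thmStructure}
Every double complex is a direct sum of squares and zigzags. Zigzags are finite-dimensional, and each has nonzero $\partial$- or $\db$-cohomology. The multiplicity of an isomorphism class of zigzags does not depend on the decomposition, and it is preserved by $E_1$-isomorphisms.
\end{theorem}

\begin{remark}\label{remarkMultiplicities}
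Conversely, if two double complexes have the same zigzag multiplicities, then projecting the first onto its zigzags and including these in the second gives an $E_1$-isomorphism. Dolbeault, Bott--Chern, Aeppli, and de Rham cohomology, as well as the pages $E_r$ for $r \geq 1$, commute with direct sums and vanish on squares. This map therefore induces an isomorphism on each of them. Finally, the $\ddb$-lemma holds if and only if every zigzag that occurs is a dot \cite[Proposition 5.17]{DGMS}.
\end{remark}

\begin{notation}
Let $\cR$ be the free abelian group on the isomorphism classes of zigzags, and let $\bL$ act on $\cR$ by raising bidegrees by $(1,1)$. The resulting action of $\Z$ on the set of isomorphism classes is free, so $\cR$ is a free $\Z[\bL^{\pm 1}]$-module. Thus the natural map
\begin{equation}\label{eqInjective}
	\cR \longrightarrow \cR \otimes_{\Z[\bL^{\pm 1}]} \Q(\bL)
\end{equation}
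is injective. For $a \in \Z_{\geq 0}$, set
\[
	P_a = \frac{\bL^a - 1}{\bL - 1} \in \Z[\bL].
\]
Let $X$ be a compact complex manifold, possibly empty or disconnected. Its $\partial$- and $\db$-cohomology are finite-dimensional, so only finitely many zigzags occur in a decomposition of $\cA_X$. We let $\e(X) \in \cR$ denote their sum, counted with multiplicity.
\end{notation}

In this notation, Stelzig's formulas read as follows.

\begin{theorem}[{\cite{StelzigBlowup}}]\label{thmBlowupFormula}
Let $Y$ and $Z$ be compact complex manifolds.
\begin{enumerate}[(a)]
\item If $V$ is a holomorphic vector bundle of rank $r$ on $Z$, then $\e(\bP(V)) = P_r \e(Z)$.
\item If $Z$ is a submanifold of $Y$ of codimension $r$, then
\[
	\e(\Bl_Z Y) = \e(Y) + (P_r - 1)\e(Z).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{remarkDegenerateBlowups}
By additivity, both formulas hold for disconnected $Y$ and $Z$. They also hold trivially for $r = 1$ and $r = 0$. In the latter case $\bP(V)$ is empty, $Z$ is a union of connected components of $Y$, and $\Bl_Z Y = Y \setminus Z$.
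\end{remark}

\subsection{Resolution and weak factorization}

Let $D$ be a simple normal crossings divisor on a complex manifold $Y$. A closed submanifold $Z$ \emph{has normal crossings with $D$} if near each point of $Z$ there are coordinates in which $Z$ is a coordinate subspace and the components of $D$ through that point are coordinate hyperplanes.

\begin{theorem}[{\cite{Hironaka, BierstoneMilman}}]\label{thmResolution}
Let $X$ be a compact complex manifold.
\begin{enumerate}[(a)]
\item Every modification of $X$ is dominated by a finite composition of blow-ups of $X$ along smooth centers.
\item If $\Sigma \subsetneq X$ is a closed analytic subset, there is a finite composition of blow-ups $Y \to X$ such that the preimage of $\Sigma$ is a simple normal crossings divisor. Each center is smooth, lies over $\Sigma$, and has normal crossings with the exceptional divisor of the preceding blow-ups, which has simple normal crossings.
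\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 0.3.1]{AKMW}, see also \cite{AbramovichTemkin}}]\label{thmWeakFactorization}
Let $Y \dashrightarrow Y'$ be a bimeromorphic map of compact complex manifolds that identifies the complements of simple normal crossings divisors in $Y$ and $Y'$, and call this common open set $U$. Then the map factors as
\[
	Y = V_0 \dashrightarrow V_1 \dashrightarrow \dots \dashrightarrow V_m = Y',
\]
where the $V_j$ are compact complex manifolds containing $U$ and the following hold.
\begin{enumerate}[(a)]
\item Each $V_j \setminus U$ is a simple normal crossings divisor.
\item Each step, or its inverse, is the blow-up of a connected submanifold that is contained in this divisor and has normal crossings with it.
\item There is an index $j_0$ such that $V_j \dashrightarrow Y$ is holomorphic for $j \leq j_0$ and $V_j \dashrightarrow Y'$ is holomorphic for $j \geq j_0$.
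\end{enumerate}
\end{theorem}

\subsection{Nilmanifolds}

Let $H$ be a simply connected nilpotent Lie group with a left-invariant complex structure, and let $\Gamma \subset H$ be a lattice. The complex structure is called \emph{rational} if it preserves the $\Q$-span of $\log \Gamma$ in the Lie algebra of $H$. The next result is needed only in Section~\ref{sectionExample}.

\begin{theorem}[{\cite{ConsoleFino}}]\label{thmConsoleFino}
If the complex structure is rational, then the inclusion of the left-invariant forms in $\cA_{\Gamma \backslash H}$ induces an isomorphism on $\db$-cohomology. By complex conjugation, it is then an $E_1$-isomorphism.
\end{theorem}

\section{The stringy class of a pair}

In this section we attach to a pair an element of $\cR \otimes \Q(\bL)$, modeled on Batyrev's formula, and prove that it is unchanged by blow-ups. The class $\e$ is defined only for compact manifolds, so we work with closed strata throughout.

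\begin{definition}
A \emph{pair} $(Y,\Delta)$ consists of a compact complex manifold $Y$ and a divisor
\[
	\Delta = \sum_{i \in I} (a_i - 1)E_i, \qquad a_i \in \Z_{\geq 1},
\]
where the $E_i$ are the components of a simple normal crossings divisor. For $J \subset I$, set
\[
	E_J = \bigcap_{i \in J} E_i, \qquad w_i = \frac{1}{P_{a_i}} - 1, \qquad w_J = \prod_{i \in J} w_i,
\]
with $E_\emptyset = Y$ and $w_\emptyset = 1$. The \emph{stringy class} of the pair is
\[
	\e_\str(Y,\Delta) = \sum_{J \subset I} w_J \e(E_J) \in \cR \otimes_{\Z[\bL^{\pm 1}]} \Q(\bL).
\]
\end{definition}

\begin{remark}\label{remarkCoefficientZero}
If $a_i = 1$, then $w_i = 0$. Components with coefficient zero can therefore be added or removed freely, so $\e_\str(Y,\Delta)$ depends only on $Y$ and $\Delta$. In particular, $\e_\str(Y,0) = \e(Y)$.
\end{remark}

\begin{theorem}\label{thmStringyInvariance}
Let $(Y,\Delta)$ be a pair as above, let $Z \subsetneq Y$ be a connected closed submanifold that has normal crossings with $\bigcup_{i \in I} E_i$, and let $\sigma\colon Y' \to Y$ be the blow-up of $Z$. Then
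\[
	\e_\str(Y', \sigma^*\Delta + K_{Y'/Y}) = \e_\str(Y,\Delta).
\]
\end{theorem}

We first record the form in which we will apply this.

\begin{corollary}\label{corRelativeCanonical}
In the situation of Theorem~\ref{thmStringyInvariance}, suppose that $\Delta = K_{Y/X}$ for a modification $Y \to X$. Then $\e_\str(Y', K_{Y'/X}) = \e_\str(Y, K_{Y/X})$.
\end{corollary}

\begin{proof}
The chain rule gives $K_{Y'/X} = \sigma^*K_{Y/X} + K_{Y'/Y}$.
\end{proof}

There is nothing to prove in Theorem~\ref{thmStringyInvariance} if $Z$ is a divisor, so for the rest of this section we assume that $Z$ has codimension $c \geq 2$. Set
\[
	I_1 = \{i \in I \mid Z \subset E_i\}, \qquad I_2 = I \setminus I_1.
\]
Let $E'_0$ be the exceptional divisor of $\sigma$, where $0 \notin I$, and let $E'_i$ be the strict transform of $E_i$. These divisors have simple normal crossings. Since $K_{Y'/Y} = (c-1)E'_0$, we have
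\[
	\sigma^*\Delta + K_{Y'/Y} = \sum_{i \in I \cup \{0\}} (a_i - 1)E'_i, \qquad \text{where} \quad a_0 = c - |I_1| + \sum_{i \in I_1} a_i.
\]
The proof rests on two lemmas, one geometric and one numerical.

\begin{lemma}\label{lemmaStrata}
Let $A \subset I_1$ and $B \subset I_2$, and set $J = A \cup B$ and $Z_B = Z \cap E_B$. Then
\[
	\e(E'_J) = \e(E_J) + (P_{c-|A|} - 1)\e(Z_B) \qquad \text{and} \qquad \e(E'_{J \cup \{0\}}) = P_{c-|A|}\e(Z_B).
\]
\end{lemma}

\begin{proof}
Near a point of $Z$, choose coordinates $z_1, \dots, z_n$ in which $Z$ is given by $z_1 = \dots = z_c = 0$ and each $E_i$ through the point is a coordinate hyperplane. For $i \in I_1$, the equation of $E_i$ is among $z_1, \dots, z_c$. Since $Z$ is connected, a divisor $E_i$ with $i \in I_2$ contains no open subset of $Z$, so its equation is among $z_{c+1}, \dots, z_n$. Therefore $Z \cap E_J = Z_B$ is a submanifold of pure codimension $c - |A|$ in $E_J$. The standard charts of the blow-up show that $E'_J$ is the blow-up of $E_J$ along $Z_B$ and that $E'_{J \cup \{0\}}$ is the projectivized normal bundle of $Z_B$ in $E_J$. This includes the case $|A| = c$, in which the $E'_i$ for $i \in A$ have no common point over $Z$. The lemma now follows from Theorem~\ref{thmBlowupFormula} and Remark~\ref{remarkDegenerateBlowups}.
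\end{proof}

\begin{lemma}\label{lemmaNumerical}
In $\Q(\bL)$ we have
\[
	\sum_{A \subset I_1} w_A P_{c - |A|} = P_{a_0} \sum_{A \subset I_1} w_A.
\]
\end{lemma}

\begin{proof}
For each $i$ we have $1 + w_i = 1/P_{a_i}$ and $\bL + w_i = \bL^{a_i}/P_{a_i}$. Setting $\Pi = \prod_{i \in I_1} P_{a_i}$, we obtain
\[
	\sum_{A \subset I_1} w_A = \prod_{i \in I_1}(1 + w_i) = \frac{1}{\Pi}
\]
and
\[
	\sum_{A \subset I_1} w_A \bL^{c - |A|} = \bL^{c - |I_1|}\prod_{i \in I_1}(\bL + w_i) = \frac{\bL^{a_0}}{\Pi}.
\]
Subtract the first equality from the second and divide by $\bL - 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmStringyInvariance}]
We group the term of $J$ with the term of $J \cup \{0\}$ in the stringy class of $Y'$. As $1 + w_0 = 1/P_{a_0}$, Lemma~\ref{lemmaStrata} gives
\[
	\e(E'_J) + w_0\e(E'_{J \cup \{0\}}) - \e(E_J) = \left(\frac{P_{c-|A|}}{P_{a_0}} - 1\right)\e(Z_B)
\]
for $J = A \cup B$. Multiplying by $w_J = w_A w_B$ and summing over $J \subset I$, we find that
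\[
	\e_\str(Y', \sigma^*\Delta + K_{Y'/Y}) - \e_\str(Y,\Delta) = \sum_{A \subset I_1} w_A\left(\frac{P_{c-|A|}}{P_{a_0}} - 1\right) \cdot \sum_{B \subset I_2} w_B \e(Z_B).
\]
The first factor vanishes by Lemma~\ref{lemmaNumerical}.
\end{proof}

\section{The double complexes of $K$-equivalent manifolds}

We can now prove our first main theorem. We begin by noting that the defining equality of a $K$-equivalence holds on every common resolution.

\begin{lemma}\label{lemmaIndependentOfW}
Let $X \leftarrow W \to X'$ and $X \leftarrow V \to X'$ be two pairs of modifications that induce the same bimeromorphic map $X \dashrightarrow X'$. If $K_{W/X} = K_{W/X'}$, then $K_{V/X} = K_{V/X'}$.
\end{lemma}

\begin{proof}
Choose modifications $f\colon T \to W$ and $g\colon T \to V$ compatible with the maps to $X$, and hence with the maps to $X'$. By the chain rule,
\[
	g^*(K_{V/X} - K_{V/X'}) = K_{T/X} - K_{T/X'} = f^*(K_{W/X} - K_{W/X'}) = 0.
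\]
Now apply $g_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainKEquivalence}]
The bimeromorphic map $X \dashrightarrow X'$ given by the $K$-equivalence identifies $X \setminus \Sigma$ with $X' \setminus \Sigma'$ for some proper closed analytic subsets $\Sigma$ and $\Sigma'$. Call this common open set $U$. Let $Y \to X$ and $Y' \to X'$ be obtained by applying Theorem~\ref{thmResolution}(b) to $\Sigma$ and $\Sigma'$. We may assume that all centers are connected. At each stage, the relative canonical divisor is supported on the exceptional divisor, so Corollary~\ref{corRelativeCanonical} and Remark~\ref{remarkCoefficientZero} give
\[
	\e(X) = \e_\str(Y, K_{Y/X}) \qquad \text{and} \qquad \e(X') = \e_\str(Y', K_{Y'/X'}).
\]

Next factor $Y \dashrightarrow Y'$ as in Theorem~\ref{thmWeakFactorization}, and set $V = V_{j_0}$. For $j \leq j_0$, the map $V_j \to X$ is a modification that is an isomorphism over $U$. Thus $K_{V_j/X}$ is an effective divisor supported on the simple normal crossings divisor $V_j \setminus U$, and Corollary~\ref{corRelativeCanonical} applies to each of the first $j_0$ steps, whichever its direction. In the same way it applies to the remaining steps, with $X'$ in place of $X$. Therefore
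\[
	\e_\str(Y, K_{Y/X}) = \e_\str(V, K_{V/X}) \qquad \text{and} \qquad \e_\str(Y', K_{Y'/X'}) = \e_\str(V, K_{V/X'}).
\]

By Lemma~\ref{lemmaIndependentOfW}, we have $K_{V/X} = K_{V/X'}$. It follows that $\e(X)$ and $\e(X')$ have the same image under the injective map \eqref{eqInjective}, so they are equal in $\cR$. In other words, every zigzag has the same multiplicity in $\cA_X$ as in $\cA_{X'}$. All of the assertions now follow from Remark~\ref{remarkMultiplicities}.
\end{proof}

\section{Minimal models}

Corollary~\ref{mainMinimal} will follow from the next proposition. For algebraic varieties, it is a standard consequence of the negativity lemma \cite[Lemma 3.39]{KollarMori}. We give the argument to make clear that no K\"ahler or projectivity hypothesis is needed.

\begin{proposition}\label{propNefImpliesKEquivalent}
Let $p\colon W \to X$ and $q\colon W \to X'$ be modifications. Suppose that
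\begin{enumerate}[(a)]
\item $q^*K_{X'} \cdot C \geq 0$ for every irreducible compact curve $C$ contracted by $p$, and
\item $p^*K_X \cdot C \geq 0$ for every irreducible compact curve $C$ contracted by $q$.
\end{enumerate}
Then $K_{W/X} = K_{W/X'}$.
\end{proposition}

\begin{proof}
Set $D = K_{W/X} - K_{W/X'}$, so that $\cO_W(D) \cong q^*K_{X'} \otimes p^*K_X^{-1}$. By symmetry, it suffices to deduce from (a) that $D \leq 0$. If we replace $W$ by a modification of it, then (a) persists and $D$ is replaced by its pullback. By Theorem~\ref{thmResolution}(a), we may therefore assume that $p$ is a composition of blow-ups along smooth centers of codimension at least two. Then there is an effective divisor $F$, whose support is the union of all $p$-exceptional divisors, such that $-F$ is $p$-ample. Indeed, at each blow-up one adds the new exceptional divisor to a large multiple of the pullback of the previous $F$. In particular, the fibers of $p$ are projective.

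Suppose that $D$ has a positive coefficient. Since $D \leq K_{W/X}$, every component with positive coefficient is $p$-exceptional. Hence there is a smallest $t \in \Q_{>0}$ for which $tF - D$ is effective, and some $p$-exceptional prime divisor $E$ is not contained in the support of $tF - D$. Choose a point of $E$ outside this support. The fiber of $E \to p(E)$ through that point is projective and has positive dimension there, so it contains an irreducible curve $C$ through the point. Then $C$ is not contained in the support of $tF - D$, so $(tF - D)\cdot C \geq 0$. On the other hand, $F \cdot C < 0$, and $D \cdot C = q^*K_{X'} \cdot C \geq 0$ by (a). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mainMinimal}]
Let $W$ be a resolution of the graph of a bimeromorphic map $X \dashrightarrow X'$. Since $X$ and $X'$ are minimal, the projection formula gives both hypotheses of Proposition~\ref{propNefImpliesKEquivalent}. Thus $X$ and $X'$ are $K$-equivalent, and Theorem~\ref{mainKEquivalence} applies.
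\end{proof}

\section{Example: quotients of Heisenberg nilmanifolds}\label{sectionExample}

In this section we prove Theorem~\ref{mainSharp}. We then use the same manifolds to exhibit a $K$-equivalence of $\ddb$-manifolds that is not resolved by any $\ddb$-manifold.

Let $H = \C^3$ with the group law
\[
	(u_1,u_2,u_3)\cdot(z_1,z_2,z_3) = (u_1 + z_1,\ u_2 + z_2,\ u_3 + z_3 + u_1z_2),
\]
and let $\Gamma = \Z[i]^3$. The forms
\[
	\varphi_1 = dz_1, \qquad \varphi_2 = dz_2, \qquad \varphi_3 = dz_3 - z_1\,dz_2
\]
are left-invariant and satisfy $d\varphi_1 = d\varphi_2 = 0$ and $d\varphi_3 = -\varphi_1 \wedge \varphi_2$. Left translations are holomorphic in the coordinates $(z_1,z_2,z_3)$, and also in the coordinates $(\overline{z}_1, z_2, z_3)$. We thus obtain two complex structures on $\Gamma \backslash H$, and we call the resulting threefolds $N_1$ and $N_2$. The first is the Iwasawa manifold. The left-invariant $(1,0)$-forms are spanned by $\varphi_1, \varphi_2, \varphi_3$ on $N_1$ and by $\overline{\varphi}_1, \varphi_2, \varphi_3$ on $N_2$. Both structures are rational, since the $\Q$-span of $\log\Gamma$ is $\Q(i)^3$.

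The group $G = \mu_4 \times \mu_4$ acts on $H$ by the automorphisms
\[
	(a,b)\colon (z_1,z_2,z_3) \mapsto (az_1, bz_2, abz_3).
\]
This action preserves $\Gamma$ and is holomorphic for both structures. Fix $n \geq 4$, and set $T = (\C/\Z[i])^{n-3}$. We identify $G$ with the $4$-torsion subgroup of the first factor of $T$ and let it act on $T$ by translation. For $k \in \{1,2\}$, the diagonal action on $N_k \times T$ is free, so
\[
	X_k = (N_k \times T)/G
\]
is a compact complex manifold of dimension $n$. Because $G$ acts freely on $T$, the map $N_k \times \{0\} \to X_k$ is a closed embedding, by which we regard $N_k$ as a submanifold of $X_k$.

\begin{lemma}\label{lemmaQuotientIsDdbar}
For $k \in \{1,2\}$, the manifold $X_k$ is a $\ddb$-manifold and $K_{X_k}^{\otimes 2}$ is trivial.
\end{lemma}

\begin{proof}
Let $\Lambda_k$ and $\Lambda_T$ be the double complexes of left-invariant forms on $N_k$ and $T$. By Theorem~\ref{thmConsoleFino}, the inclusion $\Lambda_k \otimes \Lambda_T \to \cA_{N_k \times T}$ is an $E_1$-isomorphism. It is $G$-equivariant, taking $G$-invariants is exact, and $G$ acts trivially on $\Lambda_T$. We therefore obtain an $E_1$-isomorphism
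\[
	\Lambda_k^G \otimes \Lambda_T \to \cA_{X_k}.
\]
The differentials of $\Lambda_T$ vanish, so it suffices to show that $\Lambda_k^G$ is a direct sum of dots and squares.

The monomials in the $\varphi_j$ and $\overline{\varphi}_j$ form a basis of $\Lambda_k$ consisting of $G$-eigenvectors. For such a monomial, let $m_j \in \{-1,0,1\}$ be the number of factors $\varphi_j$ minus the number of factors $\overline{\varphi}_j$. Then $(a,b) \in G$ acts on it by $a^{m_1+m_3}b^{m_2+m_3}$. Both exponents have absolute value at most $2$, so the monomial is invariant exactly when $m_1 = m_2 = -m_3$. Set
\[
	\omega_j = \varphi_j \wedge \overline{\varphi}_j \qquad \text{and} \qquad \theta = \varphi_1 \wedge \varphi_2 \wedge \overline{\varphi}_3.
\]
Then $\Lambda_k^G$ has a basis consisting of $\theta$, $\overline{\theta}$, and the eight products of distinct $\omega_j$. We compute
\[
	d\omega_1 = d\omega_2 = 0, \qquad d\omega_3 = \overline{\theta} - \theta, \qquad d\theta = d\overline{\theta} = \omega_1 \wedge \omega_2.
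\]
Each $\omega_j$ has type $(1,1)$, while $\theta$ has type $(2,1)$ on $N_1$ and type $(1,2)$ on $N_2$. In either case, $\omega_3, \theta, \overline{\theta}, \omega_1 \wedge \omega_2$ span a square. The remaining basis elements
\[
	1, \quad \omega_1, \quad \omega_2, \quad \omega_1 \wedge \omega_3, \quad \omega_2 \wedge \omega_3, \quad \omega_1 \wedge \omega_2 \wedge \omega_3
\]
are closed, since $\omega_1$ and $\omega_2$ annihilate $\theta$ and $\overline{\theta}$. They therefore span six dots, which proves the first assertion.

For the second, note that $dz_1 \wedge dz_2 \wedge dz_3$ and $d\overline{z}_1 \wedge dz_2 \wedge dz_3$ descend to nowhere vanishing holomorphic $3$-forms on $N_1$ and $N_2$, respectively. The element $(a,b)$ multiplies them by $(ab)^2$ and $b^2$, both of which lie in $\{\pm 1\}$, and it fixes the volume form of $T$. Thus the square of the product volume form descends to $X_k$.
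\end{proof}

\begin{lemma}\label{lemmaBadSubmanifolds}
The Fr\"olicher spectral sequence of $N_1$ does not degenerate at $E_1$. The threefold $N_2$ contains a smooth compact surface $S$ that is not a $\ddb$-manifold.
\end{lemma}

\begin{proof}
The first statement is classical: $\varphi_3$ is a holomorphic $1$-form on $N_1$ that is not closed, so the differential $E_1^{1,0} \to E_1^{2,0}$ is nonzero.

For the second, consider the holomorphic submersion
\[
	(\overline{z}_1, z_2)\colon N_2 \to (\C/\Z[i])^2,
\]
and let $S$ be the preimage of the diagonal. On $S$ we have $\varphi_1 = \overline{\varphi}_2$, so
\[
	i\,\varphi_2 \wedge \overline{\varphi}_2 = d(i\varphi_3)
\]
is a nonzero, semipositive, $d$-exact real $(1,1)$-form. Suppose that it equals $i\ddb f$. Since $i\ddb$ is a real operator, we may take $f$ to be real. Then $f$ is plurisubharmonic on the compact surface $S$, so it is constant, which is a contradiction.
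\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainSharp}]
For (a), take $X = X_2$, which has the required properties by Lemma~\ref{lemmaQuotientIsDdbar}. The surface $S \subset N_2 \subset X_2$ has codimension $n - 2 \geq 2$, so Theorem~\ref{thmBlowupFormula} gives
\[
	\e(\Bl_S X_2) = \e(X_2) + (\bL + \dots + \bL^{n-3})\e(S).
\]
All multiplicities on the right are nonnegative, and by Lemma~\ref{lemmaBadSubmanifolds}, some zigzag other than a dot occurs in $\e(S)$. Its shift occurs in $\e(\Bl_S X_2)$, so $\Bl_S X_2$ is not a $\ddb$-manifold.

For (b), take $X = X_1$ and $N = N_1$, which has codimension $n - 3 \geq 2$. By Lemma~\ref{lemmaBadSubmanifolds}, some zigzag in $\e(N_1)$ has a nonzero differential on its first page. As before, its shift is a direct summand of the double complex of $\Bl_{N_1} X_1$, whose Fr\"olicher spectral sequence therefore does not degenerate at $E_1$.
\end{proof}

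We finish by showing that Theorem~\ref{mainKEquivalence}(c) cannot be proved by passing the $\ddb$-lemma through a common resolution.

\begin{proposition}\label{propNoCommonResolution}
There is a $K$-equivalence $\phi\colon Y \dashrightarrow Y'$ between six-dimensional $\ddb$-manifolds such that no modification of $Y$ on which $\phi$ becomes holomorphic is a $\ddb$-manifold.
\end{proposition}

\begin{proof}
Take $n = 4$, so that $N_1$ is a smooth divisor in $X_1$. Note that $N_1$ is not a $\ddb$-manifold, by Lemma~\ref{lemmaBadSubmanifolds}. Let $Q \to X_1$ be the projective completion of the line bundle $\cO(N_1)$. Let $D_1 \subset Q$ be the zero section, and let $D_2 \subset Q$ be the graph of the section that cuts out $N_1$. Both are isomorphic to $X_1$, and they meet transversally in $Q$ along a copy of $N_1$. We view them as submanifolds of $Q \times \{0\} \subset M = Q \times \bP^1$. Near $D_1 \cap D_2$ there are coordinates on $M$, including $x,y,t$, such that
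\[
	D_1 = \{x = t = 0\} \qquad \text{and} \qquad D_2 = \{y = t = 0\}.
\]
Let $Y$ be obtained from $M$ by blowing up $D_1$ and then the strict transform of $D_2$, and let $Y'$ be obtained by blowing up in the opposite order. All four centers are isomorphic to $X_1$, so $Y$ and $Y'$ are $\ddb$-manifolds by Theorem~\ref{thmBlowupFormula} and Lemma~\ref{lemmaQuotientIsDdbar}.

The blow-up of $M$ along $D_1 \cup D_2 = \{xy = t = 0\}$ is singular along a copy of $N_1$, where it has the local equation $xy = tu$. The manifolds $Y$ and $Y'$ are its two small resolutions, so the induced map $\phi\colon Y \dashrightarrow Y'$ is a family of Atiyah flops parametrized by $N_1$. Thus $\phi$ is a $K$-equivalence, and its graph $\widetilde{Y}$ is the blow-up of $Y$ along a codimension two submanifold of the form $\bP(V)$, where $V$ has rank two on $N_1$. By Theorem~\ref{thmBlowupFormula},
\[
	\e(\widetilde{Y}) = \e(Y) + \bL(1 + \bL)\e(N_1),
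\]
so $\widetilde{Y}$ is not a $\ddb$-manifold. Any modification of $Y$ on which $\phi$ is holomorphic is also a modification of $\widetilde{Y}$. Since the $\ddb$-lemma descends along modifications \cite[Theorem 5.22]{DGMS}, it is not a $\ddb$-manifold either.
\end{proof}

\end{document}
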